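\documentclass[a4paper, 12pt]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sheaf}[1]{\mathscr{#1}}
\newcommand{\E}{\sheaf{E}}
\newcommand{\F}{\sheaf{F}}
\newcommand{\cat}[1]{\mathcal{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\SL}{SL}
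\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Chern characters of semistable sheaves on abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Chern characters of semistable sheaves, in every positive
rank, on a principally polarized abelian threefold with Picard number $1$.

A Chern character $v$ on such a threefold is an integral binary cubic form,
and the answer is phrased in terms of its discriminant $\Delta(v)$. Every
class of positive rank with $\Delta(v)\ge0$ occurs. A class with $\Delta(v)<0$
occurs if and only if it can be broken up into classes of nonnegative
discriminant along a tree of line segments in $\RR^4$. This is a purely
numerical condition, and it can be decided in finitely many steps.

The same condition decides whether there is a Bridgeland semistable object
of class $v$, at every point of the complexified K\"ahler cone. This proves
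Denef's split attractor flow criterion for the existence of such objects on
these compact Calabi--Yau threefolds. The main step is to show that a
nonempty moduli space stays nonempty when the stability condition moves
against the attractor flow.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The first thing one wants to know about a moduli space of semistable sheaves
is whether it is empty. On some surfaces there is a complete answer: on
abelian surfaces it is a single inequality (Yoshioka \cite{yoshioka}, building
on Mukai), on $\PP^2$ it involves the recursively defined exceptional slopes
(Dr\'ezet--Le Potier \cite{DLP}), and on Hirzebruch surfaces it is an algorithm
(Coskun--Huizenga \cite{CH}). We know of no threefold for which an answer has
been given in all ranks. On $\PP^3$ the classification has reached rank $4$
(Schmidt \cite{schmidt}).

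On a principally polarized abelian threefold with Picard number $1$,
Gulbrandsen \cite{gulbrandsen} constructed stable rank $2$ bundles for about
half of the Chern classes permitted by Bogomolov's inequality and
Riemann--Roch. Since then, Maciocia--Piyaratne \cite{MP} and
Bayer--Macr\`i--Stellari \cite{BMS} have constructed Bridgeland stability
conditions on abelian threefolds, and with them necessary conditions on
$\ch_3$. In the other direction, Hotchkiss--Perry \cite{HP} obtained stable
objects in certain classes from the nonvanishing of Donaldson--Thomas
invariants, using results of Oberdieck--Piyaratne--Toda \cite{OPT}. Here we
give a necessary and sufficient condition, valid in all ranks (Theorem
\ref{thm:main}).

The shape of the condition was predicted in string theory. Denef
\cite{denef,DGR} proposed that a charge is carried by a stable object exactly
when it admits a tree of attractor flows, each branch ending at a charge which
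is stable at its own attractor point. Versions of this for counting invariants
are known for quivers and for local $\PP^2$, but the compact case has remained
open; see Bousseau--Descombes--Le Floch--Pioline \cite{BDLP}. We prove the
existence criterion on our threefolds, and identify the possible end points
(Theorem \ref{thm:bridgeland}). For the end points we follow the method of
Hotchkiss--Perry. Most of the remaining classes have vanishing
Donaldson--Thomas invariants, so they need another idea. Ours is that
translating and twisting always lets us reverse a destabilizing extension,
provided that the wall is crossed against the flow.

The theorem is about torsion free sheaves. It does not say which classes
contain a locally free one.

\subsection{Notation}

We work over $\CC$. Throughout, $(X,\Theta)$ is a principally polarized
abelian threefold with Picard number $1$. Semistability of sheaves is in the
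sense of Gieseker, unless otherwise stated. The group $G=X\times\Pic^0(X)$ acts
on objects of $D^b(X)$ by translation and twist. We write
\begin{equation*}
(r,c,d,e) = r+c\,\Theta+d\,\Theta^2/2+e\,\Theta^3/6.
\end{equation*}
The Chern characters of objects in $D^b(X)$ form the lattice $\ZZ^4$, and we
refer to the Chern character of an object as its class. The Euler form is the
alternating form
\begin{equation*}
\chi(v,v') = re'-3cd'+3dc'-er',
\end{equation*}
which we extend to $\CC^4$. We put
$\gamma(\tau)=\exp(\tau\Theta)=(1,\tau,\tau^2,\tau^3)$, so that
$\chi(\gamma(s),\gamma(t))=(t-s)^3$. The upper half plane is denoted $\HH$, and
$\partial_v$ is the derivative in the direction $v$.

\section{The classification}

In this section we state the main result, which needs nothing beyond the
Euler form and one quartic polynomial.

\subsection{Flow trees}

The \emph{discriminant} of $v=(r,c,d,e)\in\RR^4$ is
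\begin{equation*}
\Delta(v) = 4(c^2-rd)(d^2-ce)-(cd-re)^2.
\end{equation*}
Let $W\subset\RR^4$ be the open set where $\Delta>0$. We say that $v$ is
\emph{aligned} with $w\in W$ if
\begin{equation*}
\chi(w,v)=0\quad\text{and}\quad \partial_v\Delta(w)>0.
\end{equation*}

\begin{definition}\label{def:admissible}
A pair $(v,w)\in\ZZ^4\times W$ is \emph{admissible} if $v$ is aligned with $w$,
and one of the following holds.
\begin{enumerate}
\item $\Delta(v)\ge0$.
\item $\Delta(v)<0$, and there are a decomposition $v=v_1+v_2$ in $\ZZ^4$ with
$\chi(v_1,v_2)\ne0$ and a number $t\ge0$, such that the segment from $w$ to
$w'=w+tv$ lies in $W$, and both $(v_1,w')$ and $(v_2,w')$ are admissible.
\end{enumerate}
\end{definition}

The definition is inductive: finitely many applications of (2) must lead to
pairs of type (1). The segments then form a tree in $W$. Note that the
decomposition determines $t$, as $\chi(w',v_1)=0$ forces
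$t=\chi(w,v_1)/\chi(v_1,v_2)$. The line $w+tv$ is the attractor flow of $v$, in
the linear coordinates of Bates--Denef \cite{BD}.

\subsection{The main theorem}

Suppose $r>0$ and that Bogomolov's inequality $D=c^2-rd\ge0$ holds. We then
define a point of $W$ by
\begin{equation}\label{eq:wv}
\begin{gathered}
w_v=(0,\,1,\,t_1+t_2,\,3t_1t_2),\\
t_1=\frac{c}{r}-(D+2),\qquad t_2=\frac{c}{r}-\frac{D}{r^2(D+2)}.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:main}
Let $(X,\Theta)$ be a principally polarized abelian threefold with Picard
number $1$, and let $v=(r,c,d,e)\in\ZZ^4$ with $r>0$. Then the following are
equivalent.
\begin{enumerate}
\item There is a semistable sheaf on $X$ with Chern character $v$.
\item $c^2-rd\ge0$, and the pair $(v,w_v)$ is admissible.
\end{enumerate}
Condition (2) can be decided in finitely many steps, and it holds whenever
$\Delta(v)\ge0$.
\end{theorem}

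In particular the answer does not depend on $X$. If $v$ is primitive, then
every semistable sheaf of class $v$ is stable, so the theorem also classifies
the primitive Chern characters of stable sheaves.

\begin{example}
Let $v=(1,0,-3,11)$. Then $\Delta(v)=-13$ and $w_v=(0,1,-28/5,9)$. The
decomposition
\begin{equation*}
v=(1,-1,1,-1)+(0,1,-4,12)
\end{equation*}
gives $t=8/5$ and $w'=\frac15(8,5,-52,133)$. The segment lies in $W$, and both
summands have discriminant zero and are aligned with $w'$. So $X$ contains a
one dimensional subscheme of class $3\Theta^2/2$ and arithmetic genus $12$.
In this small case one can also see it directly, by linking an Abel--Jacobi
curve in divisors of class $\Theta$ and $2\Theta$.
\end{example}

\begin{remark}
If $\Delta(v)$ is negative and $-\Delta(v)$ is not a square, then $v$ is not a
sum of two semihomogeneous classes. Its reduced Donaldson--Thomas invariant is
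then independent of the stability condition \cite{OPT}. It is therefore zero,
since the central charge $Z_\tau(v)$ of Section \ref{sec:stab} vanishes for
some $\tau\in\HH$. So the sheaves that the theorem provides in such classes
cannot be detected by counting.
\end{remark}

\section{Digression on binary cubic forms}

The set $W$ will serve as a parameter space for stability conditions. Here we
collect the elementary facts about it that we need.

\subsection{The Hessian}

We view $v=(r,c,d,e)$ as the symmetric trilinear form on $\RR^2$ with
\begin{equation*}
v(x,x,x)=rp^3+3cp^2q+3dpq^2+eq^3,\qquad x=(p,q).
\end{equation*}
A change of basis $g$ multiplies $\Delta$ by $(\det g)^6$ and $\chi$ by
$(\det g)^3$. The Hessian
\begin{equation*}
Q_v(x)=-\det v(x,-,-)=(c^2-rd)p^2+(cd-re)pq+(d^2-ce)q^2
\end{equation*}
is a quadratic form of discriminant $-\Delta(v)$. The classical identity
\begin{equation}\label{eq:syzygy}
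4(c^2-rd)^3=(2c^3-3rcd+r^2e)^2+r^2\Delta(v),
\end{equation}
applied in all bases, shows that $Q_v$ is positive semidefinite when
$\Delta(v)\ge0$.

\subsection{Coordinates on $W$}

For $\tau=b+iy\in\HH$, put $\xi=(-\tau,1)/\sqrt{y}\in\CC^2$. The two complex
numbers
\begin{equation*}
A_\tau(u)=u(\xi,\xi,\xi)=y^{-3/2}\chi(\gamma(\tau),u),\qquad
B_\tau(u)=u(\xi,\xi,\bar\xi)
\end{equation*}
are linear coordinates for $u\in\RR^4$. Computing $\Delta$ in the basis
$(\xi,\bar\xi)$, which has determinant $-2i$, gives
\begin{equation}\label{eq:AB}
\begin{split}
64\Delta&=(|A|^2-|B|^2)^2-4|B^2-A\bar B|^2\\
&=|A|^4-6|A|^2|B|^2+8\re(\bar AB^3)-3|B|^4.
\end{split}
\end{equation}

\begin{lemma}\label{lemma:coordinates}
The map $(z,\tau)\mapsto w=\re(z\gamma(\tau))$ is a homeomorphism from
$\CC^*\times\HH$ to $W$. For all $u\in\RR^4$ we have
\begin{equation}\label{eq:charge}
z\,\chi(\gamma(\tau),u)=\chi(w,u)+i\,\partial_u\sqrt{\Delta}(w).
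\end{equation}
\end{lemma}

\begin{proof}
The form $w=\re(z\gamma(\tau))$ has $B_\tau(w)=0$ and
$A_\tau(w)=4i\bar zy^{3/2}$, so it lies in $W$. Its Hessian vanishes at
$(-\tau,1)$, so $w$ determines $\tau$, and then also $z$. Conversely, if
$w\in W$, the polynomial $Q_w(-x,1)$ has roots $\tau\in\HH$ and $\bar\tau$.
The sequence of components of $w$ satisfies the linear recursion with this
characteristic polynomial, so $w$ is a combination of $\gamma(\tau)$ and
$\gamma(\bar\tau)$.

The real parts in \eqref{eq:charge} clearly agree. By \eqref{eq:AB} we have
$\sqrt\Delta=|A|^2/8+O(|B|^2)$ near $w$. Hence $\partial_u\sqrt\Delta(w)$ equals
$\re(\overline{A_\tau(w)}A_\tau(u))/4$, which is the imaginary part of the left
hand side.
\end{proof}

\subsection{Mass}

Let $w\in W$ correspond to $(z,\tau)$, and let $v$ be aligned with $w$. We call
$m_w(v)=|A_\tau(v)|$ the \emph{mass} of $v$. By \eqref{eq:charge},
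\begin{equation*}
m_w(v)=\sqrt8\,\partial_v\Delta^{1/4}(w).
\end{equation*}
In particular, mass is additive on classes aligned with $w$.

\begin{lemma}\label{lemma:mass}
Suppose that $w+sv$ lies in $W$ and is aligned with $v$ for all $s\in[0,t]$.
Then $m_{w+tv}(v)\le m_w(v)$.
\end{lemma}

\begin{proof}
We must show that $\Delta^{1/4}(w+sv)$ is concave in $s$. As $w$ may be
replaced by any point on the segment, it is enough to look at $s=0$. By
\eqref{eq:charge} the ratio $A_\tau(v)/A_\tau(w)$ is real, so $|A_\tau(w+sv)|$
is an affine function of $s$ near $0$. Also $B_\tau(w+sv)=sB_\tau(v)$. Now
\eqref{eq:AB} gives
\begin{equation*}
\sqrt8\,\Delta^{1/4}(w+sv)=|A_\tau(w+sv)|
-\frac{3|B_\tau(v)|^2}{2|A_\tau(w)|}\,s^2+O(s^3).\qedhere
\end{equation*}
\end{proof}

Integral classes can have arbitrarily small mass, but only when $\tau$ is close
to a cusp. The next lemma says that a light class of nonzero discriminant keeps
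$\tau$ away from the cusps.

\begin{lemma}\label{lemma:gap}
Let $u,v\in\ZZ^4$ be nonzero, and suppose that both satisfy
$|B_\tau|\le|A_\tau|$. If $\Delta(v)\ne0$ and $|A_\tau(v)|\le M$, then
$|A_\tau(u)|\ge(3/(4M))^3$.
\end{lemma}

\begin{proof}
Give $\RR^2$ the norm $\|x\|=|p+\tau q|/\sqrt y$, for which $\ZZ^2$ has covolume
$1$. If $x=\lambda\xi+\bar\lambda\bar\xi$, then $\|x\|=2|\lambda|$. Thus
\begin{equation*}
|u(x_1,x_2,x_3)|\le|A_\tau(u)|\,\|x_1\|\,\|x_2\|\,\|x_3\|,
\end{equation*}
and similarly for $v$. Choose a reduced basis $x,x'$ for $\ZZ^2$, so that
$\|x\|\le\|x'\|$ and $\|x\|\,\|x'\|\le2/\sqrt3$. Since $\Delta(v)\ne0$, one of
the integers $v(x,x,x)$ and $v(x,x,x')$ is nonzero. Hence
$1\le M\|x\|^2\|x'\|$, which gives $\|x'\|\le4M/3$. As $u$ is nonzero and
integral, we also have $1\le|A_\tau(u)|\,\|x'\|^3$.
\end{proof}

\section{Stability conditions}\label{sec:stab}

We now recall the stability conditions on $X$, and state the version of the
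main theorem that applies to them.

\subsection{The standard family}

Let $\tau=b+iy$ and $\alpha=y/\sqrt3$, and assume first that $b$ and $\alpha$
are rational. Write $(r,c_b,d_b,e_b)$ for $\exp(-b\Theta)\ch$. Tilting
$\Coh(X)$ at slope $b$ gives an abelian category $\Coh^b(X)$. On this category,
\emph{tilt stability} is defined by the slope $(d_b-\alpha^2r)/c_b$. A second
tilt, at tilt slope zero, gives the heart proposed by Bayer--Macr\`i--Toda
\cite{BMT}. We use the following facts.

\begin{enumerate}
\item[(S1)] These hearts, with the central charges
$Z_\tau=-\chi(\gamma(\tau),-)$, are Bridgeland stability conditions. They extend
to a continuous family $\sigma_\tau$, $\tau\in\HH$ \cite{MP}, \cite[Section
8]{BMS}. The group $G$ preserves semistability and phases.
\item[(S2)] The class of any $\sigma_\tau$-semistable object satisfies
\begin{equation}\label{eq:support}
|B_\tau|\le|A_\tau|.
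\end{equation}
\item[(S3)] Twisting by $\Theta$ and the Fourier--Mukai transform generate the
standard action of $\SL_2(\ZZ)$ on trilinear forms \cite{mukai}. These functors
permute the $\sigma_\tau$, up to rotating and rescaling the central charge.
\end{enumerate}

For (S2), one computes
\begin{equation*}
|A_\tau|^2-|B_\tau|^2=\frac8y\big(y^2(c_b^2-rd_b)+d_b^2-c_be_b\big).
\end{equation*}
This is a positive multiple of the quadratic form $Q_K^b$ of \cite[Lemma 8.5
and Theorem 8.7]{BMS}, with $K=3\alpha^2$. That form is nonnegative on
semistable objects for all $K$ in the interval $(\alpha^2,9\alpha^2)$. In (S3),
the statement for twists is clear. For the Fourier--Mukai transform it is proved
at particular values of $\tau$ in \cite{MP}. It follows for all $\tau$, since two
continuous families with the same central charges agree as soon as they agree
at one point \cite{bridgeland}.

\subsection{Effective pairs}

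Let $w=\re(z\gamma(\tau))$ be a point of $W$. Choose a phase $\phi$ such that
$-ze^{i\pi\phi}$ lies on the positive imaginary axis. Let $\cat{P}_w$ be the
category of $\sigma_\tau$-semistable objects of phase $\phi$. It is abelian of
finite length. It is well defined up to an even shift, which we choose locally
continuously in $w$. The left hand side of \eqref{eq:charge} is $-zZ_\tau(u)$.
So a $\sigma_\tau$-semistable object has an even shift in $\cat{P}_w$ if and
only if its class is aligned with $w$.

\begin{definition}
The pair $(v,w)$ is \emph{effective} if $\cat{P}_w$ contains a nonzero object
of class $v$.
\end{definition}

\begin{theorem}\label{thm:bridgeland}
A pair $(v,w)\in\ZZ^4\times W$ is effective if and only if it is admissible.
\end{theorem}

Given $v$ and $\tau$ with $Z_\tau(v)\ne0$, we can always choose $z$ so that $v$
is aligned with $w$. Thus the theorem decides, for all $v$ and $\tau$, whether
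there is a $\sigma_\tau$-semistable object of class $v$. The proof occupies the
next two sections. It uses wall crossing only in the following standard form.

\begin{lemma}\label{lemma:local}
Let $v\in\ZZ^4$ be nonzero.
\begin{enumerate}
\item The set of $\tau$ for which there is a $\sigma_\tau$-semistable object of
class $v$ is closed in $\HH$. The set of $w$ for which $(v,w)$ is effective is
closed in $W$.
\item Let $\E\in\cat{P}_w$ have class $v$. Let $w'$ be sufficiently close to $w$,
with $\chi(w',v)=0$. If $\chi(w',\F)\ge0$ for all subobjects $\F\subset\E$ in
$\cat{P}_w$, then $\E\in\cat{P}_{w'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is the local finiteness of walls; see Bridgeland \cite[Section
9]{bridgelandK3}. Briefly, \eqref{eq:support} passes to limits, so $Z_\tau(v)\ne0$
at a limit point in (1). Now take an object of class $v$ which is semistable at
one point of a small neighbourhood of $\tau$. By \eqref{eq:support}, its
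Harder--Narasimhan factors at another point of the neighbourhood lie in a fixed
finite set of classes. After shrinking the neighbourhood, all these factors have
the same phase as $v$ at $\tau$. This gives (1). It also shows that, if $\E$ in
(2) is unstable at $w'$, then its first factor $\F$ is a subobject in
$\cat{P}_w$. By \eqref{eq:charge}, the inequality between the phases of $\F$ and
$\E$ then reads $\chi(w',\F)<0$.
\end{proof}

\section{Classes of nonnegative discriminant}

In this section we deal with the leaves of the flow trees.

\begin{proposition}\label{prop:leaves}
Let $v\in\ZZ^4$ be nonzero with $\Delta(v)\ge0$. Then for every $\tau\in\HH$
there is a $\sigma_\tau$-semistable object of class $v$.
\end{proposition}

As in Hotchkiss--Perry \cite{HP}, the plan is to deform the threefold until a
derived equivalence turns $v$ into a class of ideal sheaves, whose
Donaldson--Thomas invariant is known. To make this work for every $v$, we first
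divide by a suitable cyclic group.

\subsection{Donaldson--Thomas invariants}

Let $Y$ be an abelian threefold with polarization $H$, and let $u$ be a Chern
character of positive rank. The reduced invariant $\DT_H(u)$ counts semistable
sheaves of class $u$ modulo $Y\times\Pic^0(Y)$. The even cohomology of $Y$
carries a quartic form, Igusa's discriminant, which is invariant under
deformations and autoequivalences. On a product of three elliptic curves, with
point classes $\eta_i$ pulled back from the factors, its value on
\begin{equation}\label{eq:normalform}
1-d_1\eta_2\eta_3-d_2\eta_1\eta_3-d_3\eta_1\eta_2+n\,\eta_1\eta_2\eta_3
\end{equation}
is $4d_1d_2d_3-n^2$. We need three known results.

\begin{enumerate}
\item[(D1)] Suppose Igusa's discriminant of $u$ is nonnegative. Then $\DT_H(u)$
is independent of $H$ and invariant under autoequivalences. Moreover it equals
the invariant counting $\sigma$-semistable objects, for all $\sigma$ in the
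component of the stability manifold containing the standard family
(Oberdieck--Piyaratne--Toda \cite[Theorem 1.1, Proposition 1.2 and Section
1.6]{OPT}). In particular, such objects exist if $\DT_H(u)\ne0$.
\item[(D2)] The number $\DT_H(u)$ is constant in connected families of
polarized abelian threefolds, provided that all semistable sheaves of class $u$
are stable and have finite stabilizers (Gulbrandsen \cite{gulbrandsenDT},
Hotchkiss--Perry \cite{HP}).
\item[(D3)] Suppose that the $d_i$ in \eqref{eq:normalform} are positive and
pairwise coprime, so that the curve class has type $(1,1,h)$ with
$h=d_1d_2d_3$. Then the invariant is, up to sign, the coefficient of $p^nq^h$ in
\begin{equation*}
(p+2+p^{-1})\prod_{j\ge1}\frac{(1+pq^j)^2(1+p^{-1}q^j)^2}{(1-q^j)^4}
\end{equation*}
(Bryan--Oberdieck--Pandharipande--Yin \cite{BOPY}, Oberdieck--Shen \cite{OS}).
\end{enumerate}

By the Jacobi triple product, the series in (D3) equals
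\begin{equation*}
\Big(\sum_{j\in\ZZ}p^{j+1/2}q^{j(j+1)/2}\Big)^2\prod_{j\ge1}(1-q^j)^{-6}.
\end{equation*}
The square contains the monomial $p^nq^{\lfloor n^2/4\rfloor}$. So the invariant
in (D3) is nonzero whenever $4h-n^2\ge0$.

\subsection{A normal form}

On a product of three elliptic curves, a class
$u=\sum u_{ijl}\,\eta_1^i\eta_2^j\eta_3^l$ is an integral trilinear form on
$\ZZ^2\times\ZZ^2\times\ZZ^2$. The autoequivalences of the three factors act
through $\SL_2(\ZZ)^3$. There are three quadratic forms attached to $u$, namely
$Q_1(x)=-\det u(x,-,-)$ and its analogues $Q_2$, $Q_3$ for the other two
arguments. The following is a variant of a reduction of Bhargava
\cite{bhargava}.

\begin{lemma}\label{lemma:cube}
Suppose that the $Q_i$ are nonzero and positive semidefinite, and that $Q_2$ and
$Q_3$ are primitive. Then $u$ is equivalent under $\SL_2(\ZZ)^3$ to a class
\eqref{eq:normalform} with positive, pairwise coprime $d_i$ and with
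$4d_1d_2d_3-n^2\ge0$.
\end{lemma}

\begin{proof}
Choose a primitive vector $x_1$ with $d_1=Q_1(x_1)>0$. As $Q_2$ is primitive,
there is a primitive $x_2$ such that $d_2=Q_2(x_2)$ is positive and prime to
$d_1$. A prime dividing the linear form $u(x_1,x_2,-)$ would divide both
determinants $d_1$ and $d_2$. So there is an oriented basis $x_3,x_3'$ on which
this linear form takes the values $1$ and $0$. Complete $x_1$ and $x_2$ to
oriented bases such that
\begin{equation*}
u(x_1',x_2,x_3)=u(x_1,x_2',x_3)=0.
\end{equation*}
In these bases $u$ has the form \eqref{eq:normalform}, and
\begin{equation*}
Q_3(px_3+qx_3')=d_3p^2-npq+d_1d_2q^2.
\end{equation*}
Since $Q_3$ is primitive, there is a $j$ such that $Q_3(x_3+jx_3')$ is positive
and prime to $d_1d_2$. Replace $x_3$ by $x_3+jx_3'$, and adjust $x_1'$ and $x_2'$
accordingly. This makes the $d_i$ pairwise coprime. The inequality holds because
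$Q_3$ is semidefinite.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:leaves}]
By taking direct sums we may assume that $v$ is primitive. By (S3) we may move
$v$ by $\SL_2(\ZZ)$, and by shifting we may change its sign.

The coefficients of $Q_v$ are, up to sign, the maximal minors of the linear map
$\ZZ^2\to\ZZ^3$ sending $x$ to $v(x,-,-)$. If $Q_v=0$, this map has a kernel,
and we can move $v$ to $(0,0,0,1)$. Skyscraper sheaves are semistable, so this
case is done. Otherwise let $k$ be the greatest common divisor of the
coefficients of $Q_v$. The map then has elementary divisors $1$ and $k$, so in a
suitable basis
\begin{equation*}
c\equiv d\equiv e\equiv0\pmod k.
\end{equation*}
The principal congruence subgroup of level $k$ is Zariski dense in $\SL_2$, so we
may assume in addition that $r>0$ and $cd\ne re$.

Step 1: the quotient. For $\Omega$ in the Siegel upper half space, let
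$X_\Omega=\CC^3/(\ZZ^3+\Omega\ZZ^3)$. Let $f\colon X_\Omega\to Y_\Omega$ be the
quotient by the point $(1/k,0,0)$. The vector $v$ defines a class on every
$X_\Omega$. It equals $f^*u$ for the primitive class
\begin{equation*}
u=r+f_*(0,c/k,d/k,e/k).
\end{equation*}
All sheaves of class $u$ have finite stabilizers. It suffices to check this for
a sheaf of class $v$ on $X_\Omega$. An element of its stabilizer fixes the
determinant of the sheaf and that of its Fourier--Mukai transform. These are two
linear equations on $X_\Omega\times X_\Omega$, whose matrix has determinant
$\pm(cd-re)\ne0$; compare \cite{gulbrandsenDT}.

Step 2: the product. Let $\Omega$ be $i$ times the identity matrix. Then
$Y_\Omega$ is a product of elliptic curves, and $f$ has degree $k$ on the first
factor. As a trilinear form,
\begin{equation*}
u((p,q),x_2,x_3)=v((p,q/k),x_2,x_3).
\end{equation*}
Thus $Q_1(p,q)=Q_v(p,q/k)$ and $Q_2=Q_3=Q_v/k$, and Lemma \ref{lemma:cube}
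applies. So Igusa's discriminant of $u$ is nonnegative, and we may drop the
polarization from the notation. By (D1) and (D3) we have $\DT(u)\ne0$ on this
threefold.

Step 3: deformation. Polarize $Y_\Omega$ by a class which pulls back to a multiple
of $\Theta$. Let $S$ be the set of $\Omega$ for which there is a strictly
semistable sheaf of class $u$. Relative moduli spaces are projective, so $S$ is
the preimage of a Zariski closed subset of the moduli space of abelian
threefolds with level structure. Write $X=X_{\Omega_0}$. Then $\Omega_0\notin S$,
since $Y_{\Omega_0}$ has Picard number $1$ and $u$ is primitive. By (D2), $\DT(u)$
is constant on the complement of $S$.

The product in Step 2 may lie in $S$, so we reach it using another polarization.
A positive definite symmetric integer matrix $L$ defines a polarization of
$X_\Omega$ for every $\Omega$ that commutes with $L$. If
$\lambda^3+l_1\lambda^2+l_2\lambda+l_3=\det(\lambda+L)$, then
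\begin{equation*}
\int v\exp(L)=rl_3+cl_2+dl_1+e.
\end{equation*}
At the diagonal matrices with entries $(0,0,0)$, $(1,0,0)$ and $(1,1,0)$, the right
hand side takes the values $e$, $d+e$ and $c+2d+e$. No prime factor of $r$ divides
all three. By the Chinese remainder theorem, there is a congruence class of
matrices $L$ modulo $r$ for which $\int v\exp(L)$ is prime to $r$. For such an $L$,
no subsheaf of smaller rank can have the same reduced Hilbert polynomial as $v$.
Hence, for a polarization of $Y_\Omega$ pulling back to a multiple of $L$, every
semistable sheaf of class $u$ is stable.

As $L$ runs through the positive definite matrices in this congruence class, and
$N$ through the positive integers, the points $iL/N$ are dense among the purely
imaginary points of the Siegel space. The latter are not contained in any proper
analytic subset. So we can choose $\Omega_1=iL/N$ outside $S$. The period matrices
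commuting with $L$ form a connected set, which covers an algebraic family and
contains both $\Omega_1$ and the point in Step 2. By (D2), we get $\DT(u)\ne0$ at
$\Omega_1$, and hence at $\Omega_0$.

Step 4: pulling back. By Lemma \ref{lemma:local}(1) we may assume that $b$ and
$\alpha$ are rational. Define $\sigma_\tau$ on $Y=Y_{\Omega_0}$ using the
$\QQ$-divisor that pulls back to $\Theta$. By (D1) there is a semistable object
$\E$ of class $u$ in its heart. Since $f^*$ preserves slope and tilt
semistability \cite[Proposition 6.1]{BMS}, it is exact for the two hearts. It is
also faithful, and it multiplies central charges by $k$.

Suppose that $\F\subset f^*\E$ is a semistable subobject of larger phase. Then
$f^*f_*\F$ is a direct sum of translates of $\F$, so it is semistable of that
phase. Hence so is $f_*\F$. But adjunction gives a nonzero map $f_*\F\to\E$, a
contradiction. Thus $f^*\E$ is semistable, and it has class $v$.
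\end{proof}

\section{The attractor flow}

We turn to the edges of the flow trees, and finish the proof of Theorem
\ref{thm:bridgeland}.

\subsection{Moving against the flow}

The following is the central point of the paper. For special Lagrangians, the
corresponding principle was argued by Denef \cite{denefSL}.

\begin{proposition}\label{prop:upstream}
Suppose that $(v,w)$ is effective, and let $t\ge0$ be such that the segment from
$w$ to $w-tv$ lies in $W$. Then $(v,w-tv)$ is effective.
\end{proposition}

It is not true that every object survives. Instead we improve a given object step
by step, much as in Langton's theorem \cite{langton}. For this we need to move
objects away from each other.

\begin{lemma}\label{lemma:move}
For any $\E_1,\E_2\in\cat{P}_w$ there is a $g\in G$ such that
$\Hom(\E_2,g\E_1)=0$.
\end{lemma}

\begin{proof}
If not, then $g\E_1$ and $\E_2$ have a common simple factor for every $g$. So $G$
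is a finite union of cosets of stabilizers of simple objects. One of these
stabilizers then has finite index, and so equals $G$, as $G$ is divisible. Thus
some nonzero sheaf is fixed by all of $G$. Being translation invariant, it is
locally free. But the determinant of a nonzero vector bundle is changed by a
general twist.
\end{proof}

\begin{lemma}\label{lemma:langton}
If $(v,w)$ is effective, then there is an $\E\in\cat{P}_w$ of class $v$ such that
$\chi(v,\F)\le0$ for all subobjects $\F\subset\E$ in $\cat{P}_w$.
\end{lemma}

\begin{proof}
Define a slope on $\cat{P}_w$ by $\nu(\F)=\chi(v,\F)/m_w(\F)$. Objects of class $v$
have slope zero. For such an object $\E$, let $\E_1\subset\E$ be the largest
subobject of maximal slope. By \eqref{eq:support}, only finitely many classes have
mass at most $m_w(v)$. So we can choose $\E$ such that the pair
\begin{equation*}
(\nu(\E_1),\,m_w(\E_1))
\end{equation*}
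is lexicographically minimal. We claim that $\nu(\E_1)=0$.

Suppose that $\nu(\E_1)>0$, and let $\E_2=\E/\E_1$. Choose $g$ as in Lemma
\ref{lemma:move}. Both $g\E_1$ and $\E_2$ lie in the heart of a t-structure. So, by
Serre duality, $\Ext^i(g\E_1,\E_2)$ vanishes for $i<0$ and $i>3$, and by the choice of
$g$ also for $i=3$. On the other hand
\begin{equation*}
\chi(g\E_1,\E_2)=-\chi(v,\E_1)<0.
\end{equation*}
Hence $\Ext^1(g\E_1,\E_2)\ne0$, and there is a nonsplit extension
\begin{equation}\label{eq:reverse}
0\to\E_2\to\E'\to g\E_1\to0
\end{equation}
in $\cat{P}_w$, with $\E'$ of class $v$.

By minimality, the largest subobject $\E_1'\subset\E'$ of maximal slope has
$\nu(\E_1')\ge\nu(\E_1)$. Now nonzero subobjects of $\E_2$ have slope less than
$\nu(\E_1)$, and those of $g\E_1$ have slope at most $\nu(\E_1)$. It follows that
$\E_1'$ injects into $g\E_1$, and that $\nu(\E_1')=\nu(\E_1)$. By minimality again,
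the mass of $\E_1'$ is at least that of $g\E_1$. So the injection is an isomorphism,
and \eqref{eq:reverse} splits. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upstream}]
Let $\E$ be as in Lemma \ref{lemma:langton}. For $s>0$ and any subobject $\F\subset\E$
in $\cat{P}_w$, we have
\begin{equation*}
\chi(w-sv,\F)=-s\,\chi(v,\F)\ge0.
\end{equation*}
By Lemma \ref{lemma:local}(2), the pair $(v,w-sv)$ is effective for all small $s>0$.
The same argument applies at each effective point of the segment, and effectivity
is a closed condition. So it holds along the whole segment.
\end{proof}

\subsection{Moving with the flow}

\begin{lemma}\label{lemma:split}
Let $(v,w)$ be effective with $\Delta(v)<0$. Then there are $t\ge0$ and $v=v_1+v_2$,
with $\chi(v_1,v_2)\ne0$, such that
\begin{enumerate}
\item $w+sv$ lies in $W$ and $(v,w+sv)$ is effective for all $s\in[0,t]$, and
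\item $(v_1,w+tv)$ and $(v_2,w+tv)$ are effective.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be the supremum of the numbers satisfying (1). Effective pairs are aligned,
so $\Delta(w+sv)$ is increasing on $[0,t)$. It tends to $-\infty$ as $s\to\infty$, so
$t$ is finite. Moreover $w'=w+tv$ satisfies $\Delta(w')\ge\Delta(w)>0$. By Lemma
\ref{lemma:local}(1) there is an $\E\in\cat{P}_{w'}$ of class $v$.

If $\chi(v,\F)\ge0$ for all subobjects $\F\subset\E$, then Lemma \ref{lemma:local}(2)
puts $\E$ in $\cat{P}_{w'+sv}$ for all small $s>0$. This contradicts the choice of
$t$. So some subobject has $\chi(v,\F)<0$, and we let $v_1$ and $v_2$ be the classes
of $\F$ and $\E/\F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bridgeland}]
Admissible pairs of type (1) are effective by Proposition \ref{prop:leaves}. For a
pair of type (2), we may assume by induction that $(v_1,w')$ and $(v_2,w')$ are
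effective. Taking a direct sum shows that $(v,w')$ is effective. Then so is $(v,w)$,
by Proposition \ref{prop:upstream}.

Conversely, fix $M>0$ and put $\delta=(3/(4M))^3$. We show that effective pairs of mass
at most $M$ are admissible, by induction on the integer part of $m_w(v)/\delta$. If
$\Delta(v)\ge0$ there is nothing to prove. Otherwise apply Lemma \ref{lemma:split},
and put $w'=w+tv$. By Lemma \ref{lemma:mass},
\begin{equation*}
m_{w'}(v_1)+m_{w'}(v_2)=m_{w'}(v)\le m_w(v)\le M.
\end{equation*}
By \eqref{eq:support} and Lemma \ref{lemma:gap}, both terms on the left are at least
$\delta$. So both are at most $m_w(v)-\delta$, and the pairs $(v_i,w')$ are admissible
by induction.
\end{proof}

\begin{proposition}\label{prop:finite}
For $v\in\ZZ^4$ and $w\in W\cap\QQ^4$, admissibility of $(v,w)$ can be decided in
finitely many steps.
\end{proposition}

\begin{proof}
Assume that the pair is aligned, and put $M=m_w(v)$. Suppose that we have a flow tree
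for $(v,w)$. By Theorem \ref{thm:bridgeland} and Proposition \ref{prop:upstream}, every
pair along every edge is effective. The estimate in the proof above then shows that the
depth of the tree is at most $M/\delta=(4/3)^3M^4$.

It remains to bound the choices at a node $(v,w)$ with $\Delta(v)<0$. Let $t_0$ be the
first positive zero of the derivative of $\Delta(w+sv)$. Alignment along the edge gives
$t<t_0$. The segment from $w$ to $w+t_0v$ is a compact subset of $W$, and at one of its
points we have
\begin{equation*}
|B_\tau(v_1)|\le|A_\tau(v_1)|\le M.
\end{equation*}
This leaves a finite, computable set of classes $v_1$. Each of them determines a
rational $t$, and the remaining conditions are polynomial inequalities with rational
coefficients.
\end{proof}

\section{From complexes to sheaves}

Finally we specialize to the stability conditions that see sheaves, and deduce Theorem
\ref{thm:main}.

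\subsection{Tilt stability}

Let $t_1<t_2$ be rational. Put $b=(t_1+t_2)/2$ and $\alpha=(t_2-t_1)/2$, and let
$\tau=b+iy$ with $y=\sqrt3\,\alpha$. Then
\begin{equation}\label{eq:wtilt}
w=(0,\,1,\,t_1+t_2,\,3t_1t_2)=\re(-i\gamma(\tau)/y),
\end{equation}
so $\cat{P}_w[1]$ consists of the objects in the heart of $\sigma_\tau$ with real
central charge. By the construction of the heart \cite[Lemma 3.2.1]{BMT}, these are the
extensions of a zero dimensional sheaf by $\F[1]$, where $\F\in\Coh^b(X)$ is zero or
tilt semistable of slope zero. Hence, for $r\ne0$:
\begin{quote}
$(\ast)$\quad The pair $((r,c,d,e),w)$ is effective if and only if there is a tilt
semistable object of slope zero and class $(r,c,d,e')$, for some $e'\ge e$.
\end{quote}

Call a torsion free sheaf \emph{weakly semistable} if it is semistable for the reduced
Hilbert polynomial with its constant term removed. For $r>0$, the walls for tilt
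stability in the region $b<c/r$ form a bounded family of nested semicircles. Outside all
of them, the tilt semistable objects are exactly the weakly semistable sheaves
\cite[Section 2]{BMS}, \cite[Section 4]{cubic}.

\begin{lemma}\label{lemma:chamber}
Let $r>0$ and $D=c^2-rd\ge0$. At the point \eqref{eq:wv}, the class $(r,c,d)$ has tilt
slope zero, and this point lies outside all walls for $(r,c,d)$.
\end{lemma}

\begin{proof}
Put $\mu=c/r$. The tilt slope vanishes when $(\mu-t_1)(\mu-t_2)=D/r^2$. Consider the
unbounded curve given by
\begin{equation*}
t_1=\mu-T,\qquad t_2=\mu-\epsilon,\qquad \epsilon=D/(r^2T),\qquad T\ge D+2.
\end{equation*}
It starts at the point \eqref{eq:wv}, so it suffices to show that it meets no wall. Along
it we have $\epsilon<1/r^2$ and $t_2-t_1>1$.

At a point of the curve, let $(r',c',d')$ be the truncated class of a subobject of slope
zero in a semistable object with truncated class $(r,c,d)$. Write
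\begin{equation*}
(r',c',d')=a_2(1,t_2,t_2^2)-a_1(1,t_1,t_1^2).
\end{equation*}
The Bogomolov inequality for tilt semistable objects gives $a_1a_2\ge0$, and
$c'-br'\ge0$ gives $a_1+a_2\ge0$. So $a_1,a_2\ge0$, and the same holds for the quotient.
Since $c'-t_2r'=a_1(t_2-t_1)$, we get
\begin{equation*}
0\le c'-t_2r'\le c-t_2r=r\epsilon<1/r.
\end{equation*}
Thus $a_1<1$, and the integer $r'=a_2-a_1$ is nonnegative. Likewise $r-r'\ge0$. It follows
that
\begin{equation*}
|c'-\mu r'|=|(c'-t_2r')-\epsilon r'|\le r\epsilon<1/r,
\end{equation*}
so $c'=\mu r'$. As both classes have tilt slope zero, $(r',c',d')$ is proportional to
$(r,c,d)$, and it defines no wall.
\end{proof}

\subsection{Gieseker stability}

The last step is the argument of Lemma \ref{lemma:langton} once more.

\begin{lemma}\label{lemma:gieseker}
If there is a weakly semistable sheaf of class $(r,c,d,e')$, then there is a semistable
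sheaf of class $v=(r,c,d,e)$ for every $e\le e'$.
\end{lemma}

\begin{proof}
A subsheaf of finite colength is again weakly semistable, so there are weakly semistable
sheaves $\E$ of class $v$. Let $\E_1\subset\E$ be the maximal destabilizing subsheaf, of
class $(r_1,c_1,d_1,e_1)$. Then $(r_1,c_1,d_1)$ is proportional to $(r,c,d)$, and
$e_1/r_1\ge e/r$. So we can choose $\E$ such that $(e_1/r_1,r_1)$ is lexicographically
minimal.

Suppose that $\E_2=\E/\E_1$ is nonzero. It is weakly semistable, and
\begin{equation*}
\chi(\E_1,\E_2)=r_1e-e_1r<0.
\end{equation*}
Let $\sheaf{L}\in\Pic^0(X)$. The sheaves $\E_2$ and $\E_1\otimes\sheaf{L}$ are slope
semistable of the same slope. A nonzero map from the first to the second identifies two
of their slope stable factors in codimension one. Comparing determinants shows that this
is possible for only finitely many $\sheaf{L}$. For general $\sheaf{L}$, Serre duality
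therefore gives $\Ext^3(\E_1\otimes\sheaf{L},\E_2)=0$, and there is a nonsplit extension
\begin{equation*}
0\to\E_2\to\E'\to\E_1\otimes\sheaf{L}\to0.
\end{equation*}
The sheaf $\E'$ is weakly semistable of class $v$. By minimality, its maximal
destabilizing subsheaf injects into $\E_1\otimes\sheaf{L}$, with the same reduced Hilbert
polynomial and the same rank. So the extension splits, a contradiction. Hence $\E=\E_1$
is semistable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both conditions imply $D\ge0$, so we assume this. By $(\ast)$ and Lemma
\ref{lemma:chamber}, the pair $(v,w_v)$ is effective if and only if there is a weakly
semistable sheaf of class $(r,c,d,e')$ with $e'\ge e$. By Lemma \ref{lemma:gieseker},
this is equivalent to (1). By Theorem \ref{thm:bridgeland}, it is equivalent to (2).
Decidability is Proposition \ref{prop:finite}.

If $\Delta(v)\ge0$, then $D\ge0$ by \eqref{eq:syzygy}. Proposition \ref{prop:leaves} gives
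a semistable object of class $v$ with real central charge, so one of $(\pm v,w_v)$ is
effective. Objects in $\cat{P}_{w_v}$ have $c_b\ge0$, and $v$ has $c_b>0$. So the sign is
positive.
\end{proof}

\subsection{A note on large classes}

Let $w$ be as in \eqref{eq:wtilt}, now for any real $t_1<t_2$. A class with $\chi(w,v)=0$
can be written
\begin{equation}\label{eq:triangle}
v=a_2\gamma(t_2)-a_1\gamma(t_1)-a_0(0,0,0,1).
\end{equation}
If $(v,w)$ is effective, then $a_1,a_2\ge0$ by Bogomolov's inequality. The inequality
conjectured in \cite{BMT}, and proved for abelian threefolds in \cite{MP,BMS}, says that
$a_0\ge0$. We end by observing that no further inequality survives on passing to large
multiples.

\begin{corollary}
Let $v\in\ZZ^4$ be of the form \eqref{eq:triangle} with $a_0,a_1,a_2>0$. Then $(nv,w)$ is
effective for all sufficiently large integers $n$.
\end{corollary}

\begin{proof}
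For computations over $\RR$ we may change basis, so that $t_1=0$ and $t_2=1$. Then
\begin{gather*}
\partial_v\Delta(w)=4(a_0+a_1+a_2),\\
\Delta(v)=4a_0a_1a_2^2-(a_0a_2+a_1a_2-a_0a_1)^2.
\end{gather*}
So $v$ is aligned with $w$, and we may assume $\Delta(v)<0$. By Heron's formula, a class
with positive coordinates $a_i$ has positive discriminant if and only if the numbers
$a_i^{-1/2}$ satisfy the strict triangle inequalities. Thus one coordinate of $v$, say
$2s$, is strictly smaller than the other two, say $a$ and $a'$. In these coordinates,
\begin{equation*}
v=v_1+v_2,\qquad v_1=(a-s,\,s,\,s),\qquad v_2=(s,\,a'-s,\,s).
\end{equation*}
Both summands are aligned with $w$ and have positive discriminant, and
$\chi(v_1,v_2)=\pm(a-2s)(a'-2s)\ne0$.

Now perturb $v_1$ in $\RR^4$, keeping $v_2=v-v_1$, so that
$t=\chi(w,v_1)/\chi(v_1,v_2)$ becomes positive. For a nonempty open set of such
perturbations, the segment from $w$ to $w+tv$ lies in $W$, and the $v_i$ have positive
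discriminant and are aligned with $w+tv$. This open set meets $\frac1n\ZZ^4$ for all large
$n$. Then $(nv,w)$ is admissible, and Theorem \ref{thm:bridgeland} applies.
\end{proof}

\end{document}
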